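# Hard balls in a box are ergodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kozlov and Smirnov showed that, for identical hard balls in a rectangular box with connected collision graph, every first integral that is polynomial in the momenta is a polynomial in the energy. We prove that every *measurable* first integral is a function of the energy, so the gas is ergodic. The number of balls, their masses and radii, and the density are arbitrary. The container may be any convex polytope.

## 1. Results

Let $N\ge2$ balls of arbitrary masses and radii move in a bounded convex polytope in $\mathbb R^d$, $d\ge2$, with elastic collisions. Fix a connected component $\Omega$ of the space of collision-free configurations. Following Smirnov [Sm], join $i$ and $j$ in the *collision graph* if $\partial\Omega$ contains a configuration whose only contact is between balls $i$ and $j$. A *first integral* is a measurable function on phase space that is almost everywhere invariant under the flow.

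**Theorem 1.** *Every first integral on $\Omega$ is almost everywhere a function of the velocities alone. For each component of the collision graph with at least two balls, it depends on their velocities only through their total kinetic energy. In particular, if the collision graph is connected, the gas is ergodic on every surface of positive energy.*

The best previous results known to me are the following.

* For identical balls in a rectangular box, Kozlov [K] excluded additional integrals polynomial in the momenta when the configuration space is connected. Smirnov [Sm] did so when only the collision graph is connected.
* In containers with flat walls, ergodicity was known for two balls: in a box (Simányi [Si1]), and in four special polygons and prisms over them (Bálint and Troubetzkoy [BT]).
* For arbitrary $N$, ergodicity was known on the torus (completed by Simányi [Si2]) and in specially designed tables [BLPS].

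Theorem 1 replaces "polynomial" by "measurable" in Smirnov's gas theorem. It thereby proves the Boltzmann–Sinai ergodic hypothesis in a box, which as far as I know was open for every $N\ge3$. No mixing property is claimed.

We deduce Theorem 1 from a statement about billiards. An *obstacle* in $\mathbb R^n$ is a closed half-space or a cylinder $C+L^\perp$. Here $L$ is a subspace of dimension at least two, and $C\subset L$ is a smooth convex body with positive curvature. The boundary of an obstacle is a *wall*.

**Theorem 2.** *Let $\Omega$ be a bounded component of the complement of finitely many obstacles. Suppose that any two walls are transverse at their common points in $\overline\Omega$. Then every first integral of the billiard in $\Omega$ is almost everywhere independent of position.*

The billiard flow is defined almost everywhere and preserves Lebesgue measure [CFS]. For convex polytopes, Theorem 2 also extends [Sm, Theorem 1] to measurable integrals.

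**Method and credit.** We show that a first integral has finite "energy". We then show that the energy vanishes, by testing against functions that avoid the singularities for a long time. This two-step strategy is that of OpenAI's proof of ergodicity for irrational triangles [O], where all walls are flat. For recent work on smooth nonpositively curved surfaces, see [RRW].

The energy comes from a Pestov identity with reflecting boundary, as in [IS]. We quantize a bounded function of the classical monotone form $\delta x\cdot\delta v$ (see [LW]), in the spirit of Morawetz estimates and escape functions [FS]. The main new step is §7. It shows that the resulting operator increases across curved walls, with errors that remain summable up to grazing collisions.

## 2. Theorem 2 implies Theorem 1

In the coordinates $x_i=\sqrt{m_i}\,q_i$ the gas is a billiard. Each ball–facet pair gives a half-space. Each pair of balls gives a round cylinder with a $d$-dimensional base space $L_{ij}$. Two walls can have parallel normals only if they come from one ball and two opposite facets, and such walls are disjoint. So Theorem 2 applies, and a first integral has the form $f(v)$.

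The stabilizer $G\subset O(n)$ of $f$ is closed and contains the reflections at all regular boundary points. For an edge $ij$, the corresponding normals fill an open subset of the unit sphere of $L_{ij}$. Products of nearby reflections then show that $G\supset O(L_{ij})$.

Suppose that $G\supset O(L)$, $\dim L\ge2$, and that $G$ contains the reflection along a vector $e\notin L$ not orthogonal to $L$. This reflection moves $L$, and $\mathfrak{so}(L)$ is a maximal subalgebra of $\mathfrak{so}(L+\mathbb Re)$. Hence $G\supset O(L+\mathbb Re)$.

Let $\mathcal C$ be a component with at least two balls. Since $L_{ij}$ and $L_{jk}$ are not orthogonal, $G$ contains the orthogonal group of the zero-momentum subspace $L_{\mathcal C}\subset\mathbb R^{d|\mathcal C|}$. The normals at regular boundary points span $\mathbb R^n$, because a generic line in any given direction leaves $\Omega$ transversally at such a point. Each normal involves only one component of the graph. A ball–facet normal for a ball in $\mathcal C$ is not orthogonal to $L_{\mathcal C}$. Therefore $G\supset O(\mathbb R^{d|\mathcal C|})$.

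Finally, an invariant function on one energy surface extends to a first integral by homogeneity. ∎

## 3. An exact identity

From now on $\Omega$ is as in Theorem 2. Let $h_j$ be the signed distance to wall $j$, positive outside the obstacle, and let $\mathbf n=\nabla h_j$. The *face* $\partial_j$ consists of the points of $\partial\Omega$ that lie on wall $j$ only. We write
$$z=(x,v),\qquad \nabla=\nabla_x,\qquad X=v\cdot\nabla,\qquad \phi_s(x,v)=(x+sv,v).$$
A *line* is an orbit of $\phi_s$. A *flight* is the part of a billiard trajectory between consecutive collisions. The flux measure on $\partial\Omega\times\mathbb R^n$ is $d\mu=|v\cdot\mathbf n|\,dS\,dv$. Reflection in the tangent plane at $y$, acting on phase space, is denoted by $\mathcal R_y$.

By truncation and scaling of velocities, it suffices to treat a real first integral $f$ with $|f|\le1$, supported in $\frac12\le|v|\le1$. We fix such an $f$ and take it constant along almost every trajectory.

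A function $g(\xi,\eta)$ also denotes the Fourier multiplier that multiplies $e^{i(\xi\cdot x-\eta\cdot v)}$ by $g(\xi,\eta)$. With this sign convention,
$$[X,g]=\dot g:=\xi\cdot\partial_\eta g,\qquad (gu)\circ\phi_s=g(\xi,\eta+s\xi)(u\circ\phi_s).\tag{3.1}$$

For a smooth radial function $F(\eta)$, let $F'$ be its radial derivative and $F''$ its Hessian. Put
$$q_F=F'/|\eta|,\qquad A_F=\xi\cdot\partial_\eta F,\qquad \mathcal W=(v\cdot\mathbf n)\nabla_v-v\,(\mathbf n\cdot\nabla_v),$$
$$\mathcal B_F(u,w)=\int_{\Omega\times\mathbb R^n}F''\nabla u\cdot\nabla w+\sum_j\int_{\partial_j\times\mathbb R^n}\nabla^2h_j(\mathcal Wu,\,q_F\mathcal Ww).$$
If $F$ is convex, $\mathcal B_F(u,u)\in[0,\infty]$ is defined for rough $u$ by taking derivatives in distributions. We call $u$ *specular* if $u\circ\mathcal R_y=u$ over every point $y$ of a face.

**Lemma 1.** *Suppose $F'$ has compact support, and $u,w$ are smooth on $\overline\Omega\times\mathbb R^n$, Schwartz in $v$, and specular. Then*
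$$\mathcal B_F(u,w)=-\langle Xu,A_Fw\rangle-\langle Xw,A_Fu\rangle .$$

*Proof.* Write $A_F=\mathcal A\cdot\nabla$, where $\mathcal A=\nabla_vq_F$ is skew-adjoint and $[\mathcal A_k,v_l]=F''_{kl}$. By (3.1), $XA_Fu=A_FXu-\nabla\cdot F''\nabla u$. Integrating $X(wA_Fu)$ by parts gives
$$\begin{aligned}&\langle Xw,A_Fu\rangle+\langle Xu,A_Fw\rangle+\langle F''\nabla u,\nabla w\rangle\\&\quad=-\int_{\partial\Omega\times\mathbb R^n}\big[(v\cdot\mathbf n)wA_Fu+(\mathbf n\cdot\mathcal Aw)Xu+w\,\mathbf n\cdot F''\nabla u\big]=\int_{\partial\Omega\times\mathbb R^n}\nabla u\cdot q_F\mathcal Ww .\end{aligned}$$
The vector $q_F\mathcal Ww$ is tangent to the wall and odd under reflection of $v$. Differentiating the specular condition along a tangent vector $\theta$ shows that the odd part of $\theta\cdot\nabla u$ is $-\nabla^2h_j(\theta,\mathcal Wu)$. ∎

Fix a convex radial $F$ with $F'=|\eta|$ for $|\eta|\le\frac12$ and $F'=1$ for $|\eta|\ge1$. We shall prove
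$$\mathcal B_F(f,f)=0.\tag{3.2}$$
This says in particular that the Fourier transform of $\nabla f$ in $v$ vanishes for $|\eta|<\frac12$. That transform is analytic in $\eta$, so $\nabla f=0$. Thus (3.2) implies Theorem 2.

## 4. Rescaling and test functions

Let $\varepsilon>0$ be small. From now on we measure $x$ in units of $\varepsilon^2$, and velocity and time in units of $\varepsilon$. A subscript $o$ marks the original units, and $\mathcal B$ is always taken in the original units. We normalize
$$dz=\varepsilon^{-3}(dx\,dv)_o,\qquad d\mu=\varepsilon^{-2}d\mu_o,$$
so that $dz=d\mu\,ds$ along lines.

Put $\sigma_j=v\cdot\nabla h_j$. Near wall $j$, for $|v|\lesssim1/\varepsilon$, we have $|\nabla^2h_j|\lesssim\varepsilon^2$ and $|X\sigma_j|\lesssim1$. For such $v$, over a small fixed original neighbourhood of $\overline\Omega$, transversality gives
$$\begin{aligned}|\{h_j\in I,\ \sigma_j\in I'\}|&\lesssim|I||I'|,\\ |\{h_j\in I,\ \sigma_j\in I',\ |h_i|\le R\}|&\lesssim\varepsilon^2R\,|I||I'|\qquad(i\ne j).\end{aligned}\tag{4.1}$$

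Fix a large constant $\vartheta_0$. The letter $\vartheta$ ranges over the numbers $2^l\vartheta_0\le2/\varepsilon$, $l\ge0$. In particular $\varepsilon\lesssim1/\vartheta$. Choose a dyadic partition $\sum\psi_\vartheta(\sigma)^2=1$ for $\vartheta_0\le|\sigma|\le 1/\varepsilon$, with $\psi_\vartheta$ supported in the *zone* $\vartheta/2\le|\sigma|\le2\vartheta$.

A further parameter $M$ satisfies $M\ge M_0\gg\vartheta_0$. Implied constants are independent of $\varepsilon,\vartheta,M$ unless indicated. The symbol $o(1)$ refers to $\varepsilon\to0$ at fixed $M$, and $k$ denotes a sufficiently large exponent.

On the layer $\mathcal U_j=\{x\in\overline\Omega,\ h_j\le5,\ |v|\le1/\varepsilon\}$ define
$$R_j=\min\big(|\sigma_j|,\ \varepsilon|\sigma_j|\min_{i\ne j}h_i\big).$$
This measures the distance to grazing and corner collisions. By (4.1),
$$\int_{\mathcal U_j}\langle\sigma_j\rangle\langle R_j\rangle^{-3}\,dz\lesssim1,\qquad\text{where }\langle t\rangle=(1+|t|^2)^{1/2}.\tag{4.2}$$

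Call a real function $u$ on $\Omega\times\mathbb R^n$ *tame* if:

* $|u|\le1$, and $u$ is supported in $|v|\le1/\varepsilon$;
* $u$ is $1$-Lipschitz along billiard trajectories;
* $Xu=0$ within original distance $\sqrt\varepsilon$ of $\partial\Omega$.

Thus $f$ is tame. A line is *bad* if it passes within distance $M$ of $\bigcup_j\{z\in\mathcal U_j:R_j\le M\}$. A tame function is *$M$-tame* if it vanishes on all flights that lie on bad lines.

A quantity depending on two tame functions is **negligible**, written $\mathrm{negl}$, if it is always $O(1)$, and is $O(M^{-1/8})+o(1)$ when either function is $M$-tame.

**Lemma 2.** *Let $\alpha=\alpha(\varepsilon)\to0$ with $\alpha\ge\varepsilon^{1/4}$. For small $\varepsilon$ there is an $M$-tame function $w$ with*
$$\|w-f\|_o\lesssim\alpha,\qquad\|X_ow\|_o\lesssim M^2\varepsilon^2/\alpha .$$
*Its boundary values converge in measure to those of $f$.*

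*Proof.* Consider a bad line near a point that makes it bad. If $|\sigma_j|\lesssim M$ there, the line spends unit time in $\{|h_j|,|\sigma_j|\lesssim M\}$. Such lines have flux $O(M^2)$ by (4.1). Otherwise $|\sigma_j|\asymp\vartheta\gg M$, and the line spends time $M/\vartheta$ in $\{|h_j|\lesssim M,\ |h_i|\lesssim M/(\varepsilon\vartheta)\}$ for some $i\neq j$. These lines have flux $O(\varepsilon M\vartheta)$, which sums to $O(M)$.

By convexity, a line contains boundedly many flights. So the bad flights have original flux $O(M^2\varepsilon^2)$.

Now use original units. Let $t(z)$ be the time along the trajectory to the nearest bad flight, counting only time spent at distance more than $\sqrt\varepsilon$ from $\partial\Omega$. Put
$$T=\alpha^2/(M\varepsilon)^2,\qquad w=f\min(1,t/T).$$
Outside the $\sqrt\varepsilon$-neighbourhood of the boundary, $\{t<T\}$ meets the support of $f$ in measure $O(M^2\varepsilon^2T)=O(\alpha^2)$. This gives both bounds. The cutoff tends to $1$ in measure and varies by $O(1/T)$ along each flight, which gives the last assertion. ∎

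**Two extensions.** Let $\kappa_0$ be a smooth cutoff equal to $1$ on $[-10,10]$ and supported in $[-11,11]$. Let $u$ be tame.

Define $u^\sharp$ on $\mathbb R^{2n}$ by continuing each flight straight into the obstacles at both ends. At time $s$ beyond an end with normal velocity $\sigma$, use the end value of $u$ times $\kappa_0(s/\min(1,c|\sigma|))$. Add overlapping continuations. We take $c$ so small that a continuation stays in the first half of its chord through the obstacle. Then $u^\sharp$ is bounded and equals $u$ over $\Omega$. Moreover $Xu^\sharp$ is bounded in $L^2$ on unit balls, since
$$|Xu^\sharp|\lesssim1+\sum_j|\sigma_j|^{-1}\mathbf 1_{|h_j|\lesssim\sigma_j^2}.$$

Define $u_j(y+sv,v)=\kappa_0(s)u(y,v)$ for $y\in\partial_j$ and $|\sigma_j(y,v)|\ge\vartheta_0$. Set $u_j=0$ elsewhere.

If $z\in\mathcal U_j$ and $R_j(z)$ is large, every line through the ball $B(z,cR_j(z))$ crosses wall $j$ within time $O(cR_j/|\sigma_j|)$. The crossing point therefore lies in $\partial_j$. Hence
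$$u^\sharp=u_j\quad\text{on }B(z,cR_j(z)).\tag{4.3}$$

## 5. Symbols

### Calculus

Write $\zeta=(\xi,\eta)$. A *weight* is a positive function satisfying $\omega(z)\lesssim\langle z-z'\rangle^C\omega(z')$. For weights $\omega(z)$ and $\mathfrak m(\zeta)$, with all derivatives of $\mathfrak m$ being $O(\mathfrak m)$, put
$$\|U\|^2_{\omega,\mathfrak m}=\int\omega\,|\mathfrak m^{1/2}U|^2dz .$$
An omitted weight equals $1$. Let $\mathrm{Op}(A)$ be the pseudodifferential operator with amplitude $A(z,z',\zeta)$ and phase $\xi\cdot(x-x')-\eta\cdot(v-v')$.

We use three standard facts from the calculus with order functions [Z, Chapters 4 and 8]. The first is the weighted Calderón–Vaillancourt theorem.

**(C1)** If $A$ and all its derivatives are $O\big(\langle z-z'\rangle^C\sqrt{\omega_1\omega_2}(z)\sqrt{\mathfrak m_1\mathfrak m_2}(\zeta)\big)$, then
$$|\langle\mathrm{Op}(A)U,U'\rangle|\lesssim\|U\|_{\omega_1,\mathfrak m_1}\|U'\|_{\omega_2,\mathfrak m_2}.$$

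**(C2)** A factor $z-z'$ in an amplitude can be exchanged for a $\zeta$-derivative. In particular, the part where $|z-z'|\ge R$ gains a factor $R^{-k}$.

**(C3)** Call a function or amplitude *slow* if each derivative in $z,z'$ gains a factor $1/\vartheta$. For slow amplitudes, one may set $z'=z$ and compute products and adjoints pointwise, with errors smaller by a factor $1/\vartheta$.

We record a consequence of (4.3), (C1) and (C2). Suppose $A$ has bounded derivatives. On the unit ball at $z\in\mathcal U_j$, the function $\mathrm{Op}(A)(u^\sharp-u_j)$ has $L^2$ norm $O(\langle R_j\rangle^{-k})$. The bound improves to $O((M+R_j)^{-k})$ if $u$ is $M$-tame. The same holds for $X(u^\sharp-u_j)$. By (4.2) we obtain:

**(R)** In a bilinear expression localized to $\mathcal U_j$, with coefficient $O(\langle\sigma_j\rangle)$, replacing $u^\sharp,w^\sharp$ by $u_j,w_j$ has negligible cost. So does discarding the region $R_j\lesssim1$.

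### Weights

Set
$$\Lambda=(1+|\xi|^4+|\eta|^2)^{1/2},\qquad\rho=\Lambda+\Lambda^{2/3}+\varepsilon^3|\eta|^2,\qquad a=\frac{\xi\cdot\eta}\rho,$$
$$m=\frac{\langle a\rangle^{-12}}\rho,\qquad m_*=\langle a\rangle^2m,\qquad m_+=\frac m{\langle a\rangle}\Big(\frac{\langle\xi\rangle^2}\rho\Big)^{1/3},\qquad m_-=\frac{m^2}{m_+}.$$
Let $S(\mathfrak m)$ be the class defined by $|\partial_\xi^\beta\partial_\eta^\gamma A|\lesssim\mathfrak m\,\rho^{-|\gamma|/2}$.

We have $\langle\xi\rangle^2+|\eta|\lesssim\rho\lesssim\Lambda^2$. It follows that $\rho,\langle a\rangle,m,m_*,m_\pm$ are weights, uniformly in $\varepsilon$, and that each belongs to its own class. They change by bounded factors under $\eta\mapsto\eta+s\xi$ for bounded $s$. Directly from the definitions,
$$\langle\xi\rangle^2m_*\lesssim(\langle\xi\rangle^2m_+)^{3/4},\qquad\langle\xi\rangle^2m_-\lesssim(\langle\xi\rangle^2m_+)^{1/2}\lesssim1,\qquad m^2\lesssim m_+.\tag{5.1}$$

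Call $g\in S(1)$ *admissible* if it is real, is $O(n)$-invariant, vanishes at $\xi=0$, and satisfies
$$\partial_\xi g=g_1\eta+g_2\xi,\qquad\partial_\eta g=p\,\xi,\qquad g_1,p\in S(m),\quad g_2\in S(\langle a\rangle m).\tag{5.2}$$
Here $g_1,g_2$ are scalars and $p$ is a matrix. We need three admissible symbols. Below, $e=\eta/|\eta|$ and $\Pi=I-e\otimes e$.

**The monotone symbol.** Let $g_0=\int_0^a\langle t\rangle^{-12}dt$. Since $\partial_\xi\rho\in\xi S(1)$, it is admissible, with $g_1=m$. Differentiation gives $\dot g_0=\xi\cdot p_0\xi-2\varepsilon^3a^2\langle a\rangle^{-12}$, where
$$p_0=m\Big(I-\big(\Lambda^{-1}+\tfrac23\Lambda^{-4/3}\big)\frac{\eta\otimes\eta}\rho\Big)+m\,\frac{|\xi|^2I-\xi\otimes\xi}{\langle\xi\rangle^2}.$$
The second summand annihilates $\xi$. We claim that
$$p_0\gtrsim m_+I+m\Pi.\tag{5.3}$$
The first summand equals $m$ on $e^\perp$. Its eigenvalue on $e$ is at least
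$$\frac m\rho\Big(\frac{1+|\xi|^4}\Lambda+\frac{\Lambda^{2/3}}3+\varepsilon^3|\eta|^2\Big)\gtrsim m\rho^{-1/3}.$$
This proves (5.3) if $\langle\xi\rangle\lesssim\langle a\rangle$. If $|\eta|\le\langle\xi\rangle^2$ or $\varepsilon^3|\eta|\ge1$, the eigenvalue is even $\gtrsim m$. In the remaining case $\rho\asymp|\eta|$ and $|e\cdot\xi|\lesssim\langle a\rangle\ll|\xi|$. Then $\xi$ is almost orthogonal to $e$, and the two summands together are $\gtrsim mI$.

**An auxiliary symbol.** The symbol $g_*=|\xi|^2m_+$ is admissible, by the same formulas for the derivatives of $a$ and $\rho$.

**The test symbol.** Let $\mathsf S$ be convolution in $x$ with a smooth radial probability density $\mathsf s$ supported in the unit ball. Write its symbol as $\Psi(|\xi|^2)$. Let $\varphi$ be smooth and nondecreasing, equal to $0$ below $1$ and to $1$ above $2$. With $\lambda=|\eta|$, put
$$g_\flat=\varphi(\lambda)\big(1-\varphi(\varepsilon^3\lambda)\big)(e\cdot\xi)\Psi(\mathfrak a),\qquad\mathfrak a=(e\cdot\xi)^2+\frac{|\Pi\xi|^2}{1+\lambda\varphi(\lambda/2)}.$$
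On the support, $\rho\lesssim\lambda(1+\mathfrak a)$ and $a^2\le\mathfrak a$. Since $\Psi$ decreases rapidly and $\partial_\eta(e\cdot\xi)=\Pi\xi/\lambda$, the symbol $g_\flat$ is admissible. Moreover,
$$\dot g_\flat=\xi\cdot(p_1+c_\flat\Pi)\xi+\varepsilon^3r_\flat,\qquad p_1=\varphi'(\lambda)\Psi(|\xi|^2)\,e\otimes e.\tag{5.4}$$
Here $c_\flat\in S(m)$, the symbol $r_\flat$ is bounded, and both vanish for $\lambda\le1$.

### The balance law

For admissible $g$ and tame $u,w$, define the signed boundary flux
$$\mathcal F(u,w)=\int_{\partial\Omega\times\mathbb R^n}\operatorname{sgn}(v\cdot\mathbf n)\,w\,(gu^\sharp)\,d\mu .$$
Integrating $X(w\,gu^\sharp)$ along flights gives
$$\int_{\Omega\times\mathbb R^n} w\,\dot gu^\sharp+\mathcal F(u,w)=-\langle Xw,gu^\sharp\rangle_\Omega-\langle Xu,g(\mathbf 1_\Omega w)\rangle_\Omega+\mathrm{negl}.\tag{5.5}$$
The last term comes from the part of $Xu^\sharp$ inside the obstacles. In zone $\vartheta$ this part lies at distance $\gtrsim\vartheta$ from $\Omega$, so it contributes $O(\vartheta^{-k})$. The part with $|\sigma|\le\vartheta_0$ contributes $O(1)$. If $u$ is $M$-tame, the part with $|\sigma|\le cM$ vanishes. If $w$ is $M$-tame, that part lies at distance $\gtrsim M$ from the support of $w$.

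## 6. The interior term

Choose a smooth $\chi_0$, equal to $0$ below $1$ and to $1$ above $4$, such that
$$\int_0^\infty(1-\chi_0^2)\,dh=\int_0^\infty(1-\chi_0^2)\,h\,dh=0.\tag{6.1}$$
It is allowed to exceed $1$. Put $\chi=\mathbf 1_\Omega\prod_j\chi_0(h_j)$ and
$$\mathcal E_p(u,w)=\langle p\,\chi\nabla u,\chi\nabla w\rangle,\qquad E(u)=\mathcal E_{p_0}(u,u).$$
For each $\varepsilon$ this is finite, because $m\lesssim\langle\xi\rangle^{-2}$.

Fix a wall $j$; we often suppress this index. Let $\Gamma_\vartheta$ be the set of $(y,v)$ such that $y$ lies on the wall within distance $\varepsilon^{-1}\vartheta^{-1/2}$ of $\partial_j$, $|v|\le1/\varepsilon$, and $\vartheta/8\le|\sigma_j|\le8\vartheta$. Define
$$\omega_\vartheta=\langle\operatorname{dist}(\cdot,\Gamma_\vartheta)\rangle^{-k},\qquad\bar\omega_\vartheta=\vartheta\int_{-5}^5\omega_\vartheta\circ\phi_\tau\,d\tau,\qquad E_\vartheta(u)=\|\chi\nabla u\|^2_{\bar\omega_\vartheta,m_+}.$$
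The first weight describes a layer of unit thickness, and the second a time window of bounded length. They satisfy
$$\int\omega_\vartheta\lesssim\vartheta,\qquad\int\bar\omega_\vartheta\lesssim\vartheta^2,\qquad\sum_\vartheta\bar\omega_\vartheta\lesssim1.$$
By (5.3), $\sum E_\vartheta(u)\lesssim E(u)$. Set
$$b_\vartheta(u)=\min_{\delta\in\{1,\vartheta^{-1/2}\}}\big(\delta^{-1}E_\vartheta(u)+\delta\varepsilon\vartheta^2+\vartheta^{-1}\big)\lesssim\vartheta^{1/2}(1+E(u)).\tag{6.2}$$

**Lemma 3.** *For tame $u$,*
$$\vartheta\|\nabla u^\sharp\|^2_{\omega_\vartheta,m_+}+\vartheta\|\nabla u_j\|^2_{\omega_\vartheta,m_+}+\|\nabla u_j\|^2_{\bar\omega_\vartheta,m_+}\lesssim b_\vartheta(u).$$

*Proof.* We treat the outgoing half of $\Gamma_\vartheta$; for the incoming half, reverse time. Let $\omega^\tau$ be its weight transported by $\phi_\tau$.

The function $u_j$ is constant along lines for $|s|\le10$. By (3.1) and (C1), the numbers $\|\nabla u_j\|^2_{\omega^\tau,m_+}$, $|\tau|\le5$, are therefore comparable up to an error $O(\vartheta^{-2})$.

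Take $\tau\in[\delta/2,\delta]$. Within distance $c\delta\vartheta$ of the transported set we have $u_j=u$ and $\chi=1$, except where $|h_i|\lesssim\delta/\varepsilon$ for some $i\ne j$. By (4.1), the set where these equalities fail has $\omega^\tau$-mass $O(\delta\varepsilon\vartheta+\vartheta^{-2})$. Since $\|\nabla U\|_{\omega,m_+}\lesssim\|U\|_\omega$, we obtain
$$\|\nabla u_j\|^2_{\omega^\tau,m_+}\lesssim\|\chi\nabla u\|^2_{\omega^\tau,m_+}+\delta\varepsilon\vartheta+\vartheta^{-2}.$$
The average of the first term over $\tau\in[\delta/2,\delta]$ is $O(E_\vartheta/(\delta\vartheta))$. This proves both bounds for $u_j$.

Finally, (4.1) and (4.3) give $\|u^\sharp-u_j\|^2_{\omega_\vartheta}\lesssim\varepsilon\vartheta^{1/2}+\vartheta^{-2}$. ∎

Define
$$\mathcal L(u,w)=\sum_{j,\vartheta}\vartheta^{-1/2}\,b_\vartheta(u)^{1/2}\,(1+b_\vartheta(w))^{1/4},$$
where the sum is restricted to $\vartheta\ge cM$ if either function is $M$-tame. By (6.2), each summand is
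$$\lesssim\vartheta^{-1/8}(1+E(u))^{1/2}(1+E(w))^{1/4}.\tag{6.3}$$

If an amplitude $A$ and all its derivatives are $O(\langle z-z'\rangle^C\langle\operatorname{dist}(x,\partial\Omega)\rangle^{-k}m)$, then
$$\langle\mathrm{Op}(A)\nabla u^\sharp,\nabla w^\sharp\rangle=O(\mathcal L(u,w))+\mathrm{negl}.\tag{6.4}$$
To see this, split $A$ into pieces bounded by the weights $\omega_\vartheta$. Apply (C1) with $m=\sqrt{m_+m_-}$. By (5.1) and Lemma 3,
$$\|\nabla w^\sharp\|^2_{\omega_\vartheta,m_-}\lesssim\|\nabla w^\sharp\|_{\omega_\vartheta,m_+}\|w^\sharp\|_{\omega_\vartheta}\lesssim b_\vartheta(w)^{1/2}.$$
Zones $\vartheta<cM$ lie at distance $\gtrsim M$ from the support of an $M$-tame function, so they are negligible in that case. We use this last observation below without comment.

**Lemma 4.** *For $q\in S(1)$, the integral $\int_{\Omega\times\mathbb R^n}(1-\chi^2)\,w\,qu^\sharp$ is negligible. For a fixed vector-valued Schwartz symbol $q$, so is*
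$$\int_{\Omega\times\mathbb R^n}w\,\nabla\chi^2\cdot qu^\sharp-\int_{\partial\Omega\times\mathbb R^n}w\,\mathbf n\cdot qu^\sharp .$$

*Proof.* By (R), replace $u^\sharp,w,\chi$ by $u_j,w_j,\chi_0(h_j)$. Put $U=qu_j$. By (3.1), the functions $U,XU,X^2U$ are bounded in $L^2$ on unit balls.

Consider a line that crosses the wall with normal velocity $\sigma$. For $0\le h\le4$, the function $w_j$ is constant on it, and
$$s=h/\sigma+O(|\sigma|^{-3}),\qquad ds/dh=1/\sigma+O(|\sigma|^{-3}).$$
Expand $U$ to first order in $s$ and use (6.1). The contribution of the line is
$$\lesssim\sigma^{-2}\int_{0\le h\le4}(|U|+|XU|+|X^2U|)\,ds .$$
Hence zone $\vartheta$ contributes $O(1/\vartheta)$, and the sum is negligible.

For the second assertion, the measure $(\chi_0^2)'dh-\delta_0$ has the same two vanishing moments. Freezing $\mathbf n$ along the line costs $O(\varepsilon)$ per zone. ∎

**Lemma 5.** *Let $p\in S(m)$ be real, even and symmetric, and let $\beta=\xi\cdot p\xi$. Then*
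$$\tfrac12\int_{\Omega\times\mathbb R^n}(w\,\beta u^\sharp+u\,\beta w^\sharp)=\mathcal E_p(u,w)+O(\mathcal L(u,w))+\mathrm{negl}.$$

*Proof.* By Lemma 4 we may replace $\mathbf 1_\Omega$ by $\chi^2$. We must then compare the three operators
$$\tfrac12(\chi^2\beta+\beta\chi^2),\qquad\tfrac12\,\xi\cdot(\chi^2p+p\chi^2)\xi,\qquad\xi\cdot\chi p\chi\,\xi .$$
The last two differ by a term of the form (6.4), with amplitude $\frac12(\chi(x)-\chi(x'))^2p$.

The difference of the first two has Fourier kernel
$$\tfrac12\widehat{\chi^2}(\xi-\xi')\,(\xi-\xi')\cdot\big(p(\xi,\eta)\xi-p(\xi',\eta)\xi'\big).$$
It is therefore an average over $r\in[0,1]$ of operators with amplitudes $-\frac12\nabla^2\chi^2(x_r):q(\zeta)$. Here $x_r=(1-r)x+rx'$ and $q=\partial_\xi(p\xi)\in S(\langle\xi\rangle m)$.

By (R) and $|\nabla\mathbf n|\lesssim\varepsilon^2$, we may use $u_j,w_j$ and replace $\nabla^2\chi^2$ by $(\chi_0^2)''\mathbf n\otimes\mathbf n$. With $\sigma=v\cdot\mathbf n(x_r)$,
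$$\psi_\vartheta^2(\sigma)(\chi_0^2)''\,\mathbf n\otimes\mathbf n=v\cdot\nabla\big(\sigma^{-1}\psi_\vartheta^2(\sigma)(\chi_0^2)'\,\mathbf n\otimes\mathbf n\big)+O(\vartheta^{-2}).$$
The error is supported in the layer and contributes $O(1/\vartheta)$.

In the main term, integrate by parts with $v\cdot(\nabla_x+\nabla_{x'})$, which annihilates the phase. The terms containing $Xu_j$ or $Xw_j$ are $O(\vartheta^{-k})$ by (C2). The remaining term contains $w_j(z)\,(v-v')\cdot\nabla u_j(z')$. Exchange $v-v'$ for $\partial_\eta$, and note that $\partial_\eta q\in S(m)\subset S(m_+^{1/2})$. This term is thus
$$\lesssim\vartheta^{-1}\|\nabla u_j\|_{\omega_\vartheta,m_+}\|w_j\|_{\omega_\vartheta}+\vartheta^{-2}\lesssim\vartheta^{-1}b_\vartheta(u)^{1/2}.\qquad∎$$

## 7. The collision term

### Interpolating a collision

Fix $j$ and $\vartheta$. Choose a partition $\sum\pi_\iota^2=1$ on the wall, pulled back from the boundary of its base. We take the supports in the base to have original size $\varepsilon\vartheta^{1/8}$ and bounded overlap. Regard $\varpi=\pi_\iota(y)\psi_\vartheta(\sigma)$ as a function of a line, through its collision $(y,v)$.

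For one such patch, put the origin at its centre and take $e_n$ as the normal there. Write $L=L'\oplus\mathbb Re_n$, and let $x_\parallel$ denote the $L'$-component of $x$. The wall is
$$x_n=-H(Y),\qquad Y=\varepsilon x_\parallel,\qquad|Y|\lesssim\vartheta^{1/8}.$$
Here $H(0)=0$, $\nabla H(0)=0$ and $H''\asymp I$, and the higher derivatives of $H$ are bounded. For a flat wall, take one patch with $L'=0$ and $H=0$.

For $-1\le t\le1$, let $\Sigma_t$ be the surface $x_n=-tH(Y)$. Identify these surfaces by vertical projection $y\mapsto y_t$. Let $O_t(y)$ be the plane rotation that takes $e_n$ to the upward normal of $\Sigma_t$. Define
$$\Phi_t(y,\upsilon,s)=(y_t+sO_t\upsilon,\ O_t\upsilon),\qquad\upsilon_n\asymp\vartheta .$$
At $t=1$ this parametrizes the outgoing lines. At $t=-1$ it parametrizes the corresponding incoming lines, reflected in the plane $x_n=0$.

All relevant points lie in the convex box
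$$|x_n|\lesssim\vartheta,\qquad|\varepsilon x_\parallel|\lesssim\vartheta^{1/8},\qquad v_n\asymp\vartheta,\qquad|v|\le2/\varepsilon .$$
On this box, the collision coordinates $s(z),Y(z)$ are determined by
$$Y=\varepsilon(x_\parallel-sv_\parallel),\qquad x_n-sv_n+tH(Y)=0.$$
By the implicit function theorem, their derivatives of order $l\ge1$ are $O(\vartheta^{-l})$. Introduce the $L'$-valued expressions
$$W_v(\theta)=\varepsilon(v_n\theta_\parallel-\theta_nv_\parallel),\qquad V=W_v(\nabla_v+s\nabla_x).$$
The fields $V$ rotate the velocity while fixing the collision point and $s$. Differentiating the two equations gives
$$dY=Q\,W_v(dx-s\,dv),\qquad Q=(v_nI+t\varepsilon v_\parallel\otimes\nabla H)^{-1}=v_n^{-1}\big(I+O(\vartheta^{-7/8})\big).\tag{7.1}$$

Choose a smooth $\kappa$ supported in $[-1,1]$ with $\int\kappa^2=1$. Choose a smooth $\kappa_1$ supported in $[-3,3]$ and equal to $1$ on $[-2,2]$. Define $u^t$ by
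$$u^t\circ\Phi_t=\kappa_1(s)\,\varpi\,u_j(y,O_1\upsilon).$$
The right side does not depend on $t$. Put
$$\mathcal F_t(u,w)=\int\kappa(s)^2\,w^t(z)\,\big[g(\xi,\eta-s(z)\xi)u^t\big](z)\,J\,dz .$$
Here $J\asymp1$ is the ratio of the area elements of $\Sigma_1$ and $\Sigma_t$. It is slow, and $\Phi_t^*(J\,dz)=d\mu\,ds$ does not depend on $t$.

**Lemma 6.** *For admissible $g$, summing over walls, zones and patches,*
$$\mathcal F(u,w)=\sum\big(\mathcal F_1(u,w)-\mathcal F_{-1}(u,w)\big)+O\big(\min(\mathcal L(u,w),\mathcal L(w,u))\big)+\mathrm{negl}.$$

*Proof.* Along a line we have the trace inequality
$$|U(0)|\lesssim\int_0^{1/\langle\sigma\rangle}(\langle\sigma\rangle|U|+|XU|)\,ds.$$
Together with (R), it lets us replace $u^\sharp,w$ by $u_j,w_j$.

By (3.1), the $s$-derivative of $[g(\xi,\eta-s\xi)u_j](y+sv,v)$ is the same expression with $Xu_j$ in place of $u_j$. For $|s|\le1$, the support of $Xu_j$ is at distance $\gtrsim\vartheta$. So we may average this expression against $\kappa^2ds$ at negligible cost.

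It remains to insert the factor $\sum\varpi(z)\varpi(z')\kappa_1(s(z'))$ in the kernel. Pairs with $|z-z'|\ge c\vartheta$ are negligible by (C2). For the other pairs, the error factor is $\frac12\sum(\varpi(z)-\varpi(z'))^2$. We have
$$\nabla_x\varpi=O(\vartheta^{-9/8}),\qquad\nabla_v\varpi=O(\vartheta^{-1}),\qquad\partial_\eta^2g\in\xi S(m).$$
By (C2), the error amplitude lies in $\vartheta^{-17/8}S(1)+\vartheta^{-2}\xi S(m)$. The window has measure $O(\vartheta^2)$, so the first part contributes $O(\vartheta^{-1/8})$. In the second part, let $\xi$ act on either function and apply Lemma 3.

Since $g$ commutes with reflection in $x_n=0$, the incoming contribution is $-\mathcal F_{-1}$. ∎

### The derivative in $t$

In the following norms, take the $\ell^2$ sum over the patches of a zone. In particular $\|u^t\|\lesssim\vartheta$. Put
$$K(u)=\vartheta^{-1/2}\|Vu^t\|_m,\qquad N(u)=1+\|\nabla u^t\|_{m_*},\qquad D(u)=\|\nabla u^t\|_{m_+}.$$
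From here on, $\mathcal F_t$ is also summed over the patches of the zone.

We also need enlarged cutoffs $\tilde\varpi,\tilde\kappa_1$ of the same kind. They equal $1$ near the supports of $\varpi,\kappa_1$, and are supported in $\vartheta/4\le|\sigma|\le4\vartheta$ and $|s|\le4$. Let $\tilde K,\tilde N$ be the corresponding norms. Let
$$K^\circ(u)=\vartheta^{-1/2}\|\tilde\kappa_1\tilde\varpi\,Vu\|_m,$$
where $V$ is applied to the transported boundary values before the cutoffs.

**Lemma 7.** *Let $g$ be admissible. Then*
$$|\partial_t\mathcal F_t(u,u)|\lesssim K^2+\vartheta^{-1/2}KN+\vartheta^{-3/4}N.\tag{7.2}$$
*For $g=g_0$,*
$$\partial_t\mathcal F_t(u,u)\ge cK^2-C\big(\vartheta^{-1/2}KN+\vartheta^{-3/4}N\big).\tag{7.3}$$
*Both estimates also hold with the enlarged cutoffs. Moreover,*
$$|\partial_t\mathcal F_t(u,w)|+|\partial_t\mathcal F_t(w,u)|\lesssim K^\circ(u)\big(K(w)+\vartheta^{-1/2}N(w)\big)+\vartheta^{-3/4}\tilde N(u).\tag{7.4}$$

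*Proof.* For fixed $\varepsilon$ we have $m\lesssim_\varepsilon\langle\zeta\rangle^{-2}$. All expressions are therefore continuous in the $L^2$ boundary data, and we may compute with smooth data. Amplitudes are extended from the box by slow cutoffs.

*Step 1: subtract a rigid motion.* The deformation $\Phi_t$ is generated by
$$Z=B(Y)\cdot V-H(Y)\partial_{x_n},\qquad B=\frac{\nabla H}{1+t^2\varepsilon^2|\nabla H|^2}.$$
Indeed, $\dot O_tO_t^{-1}v=\varepsilon\big(v_nB-(B\cdot v_\parallel)e_n\big)$.

Fix $z$. Let $Z_z$ be the infinitesimal Euclidean motion made of this rotation about the collision point of $z$ and the translation $-H(Y)e_n$. It agrees with $Z$ at $z$, and it commutes with every $O(n)$-invariant multiplier. At another point $z'$, with $Y'=Y(z')$,
$$Z_z-Z=(B(Y)-B(Y'))\cdot V+T\cdot\nabla_x,$$
$$T=\big(H(Y')-H(Y)-B(Y)\cdot(Y'-Y)\big)e_n-t\varepsilon\big(H(Y')-H(Y)\big)B(Y).$$
By Taylor's formula, with bounded slow tensors $c_1,c_2$,
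$$T=\big(\vartheta^{-3/4}c_1+\vartheta^{-1}c_2\cdot(z-z')\big)(Y-Y').\tag{7.5}$$
Let $\mathsf k_s$ be the kernel of $g(\xi,\eta-s\xi)$. Since $\partial_tu^t=-Zu^t$, we obtain the exact formula
$$\partial_t\mathcal F_t=\iint\kappa^2J\,w^t(z)\,\mathsf k_{s(z)}(z-z')\,\big((Z_z-Z)u^t\big)(z')\,dz'dz.\tag{7.6}$$
Both parts of $Z_z-Z$ contain the factor $Y-Y'$.

*Step 2: compute the amplitude.* Write $\Delta=z-z'=(\Delta_x,\Delta_v)$ and $s=s(z)$. Integrating (7.1) along the segment gives
$$Y-Y'=\bar Q\,W_v(\Delta_x-s\Delta_v)+\vartheta^{-1}c_3\Delta_v+\varepsilon\vartheta^{-1}c_4(\Delta_v,\Delta).$$
Here $\bar Q$ is the average of $Q$, and $c_3,c_4$ are bounded and slow. Set
$$\mathsf w=W_v(\eta-s\xi),\qquad\mathsf w'=W_{v'}(\eta-s(z')\xi),\qquad\Xi=(\xi,\vartheta^{-1}).$$
For the rest of the proof, $S(\cdot)$ denotes slow amplitudes. By (C2) and (5.2), the kernel $(Y-Y')\mathsf k_s$ has amplitude
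$$i\,g_1(\xi,\eta-s\xi)\,\bar Q\,\mathsf w+\vartheta^{-1}\Xi\,S(\langle a\rangle m).\tag{7.7}$$

Integration by parts exchanges $i\mathsf w$ for $V$ acting on $w^t$, and $-i\mathsf w'$ for $V$ acting on $u^t$. It exchanges $\xi$ for $\nabla$ acting on either function. Each exchange leaves a further term in which the exchanged factor is replaced by $O(1/\vartheta)$. Hence (7.5)–(7.7) give
$$\partial_t\mathcal F_t=\big\langle\mathrm{Op}\big(\kappa^2Jg_1(\bar B'\bar Q)^{\mathsf T}\big)Vu^t,Vw^t\big\rangle+\langle\mathrm{Op}(A_2+A_3)u^t,w^t\rangle,\tag{7.8}$$
where $\bar B'$ is the average of $DB$ between $Y$ and $Y'$, and
$$A_2\in\vartheta^{-1}(\mathsf w,\mathsf w')\,\Xi\,S(\langle a\rangle m),\qquad A_3\in\vartheta^{-7/4}\,\Xi\,S(\langle a\rangle m\rho^{1/2}).$$

In $A_2$ we may use either $\mathsf w$ or $\mathsf w'$ throughout. Indeed, $\mathsf w-\mathsf w'$ is a combination, with bounded slow coefficients, of $\varepsilon\Delta_v\otimes(\eta-s\xi)$ and $\vartheta^{-1}\Delta\otimes\xi$. An $\eta$-derivative gains $\rho^{-1/2}$, while $|\eta|\le\rho$ and $|\xi|\lesssim\rho^{1/2}$. So by (C2), this difference produces an amplitude of type $A_3$.

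*Step 3: upper bounds.* We have $\langle a\rangle m=\sqrt{mm_*}$ and $\langle a\rangle m\rho^{1/2}\le\sqrt{m_*}$. By (C1), the last term of (7.8) is
$$\lesssim\vartheta^{-1/2}K(u)N(w)+\vartheta^{-7/4}N(u)\|w^t\|.$$
The first term is $O(K(u)K(w))$. This proves (7.2).

For (7.4), absorb the cutoff $\kappa_1\varpi$ of $u$ into the amplitudes before integrating by parts. Differentiating this cutoff in the main term gives an amplitude of type $A_2$. In every $A_2$ term, put $V$ on $u$ and $\Xi$ on $w$. In every $A_3$ term, put $\Xi$ on $u$. The enlarged cutoffs equal $1$ on the supports of all these amplitudes. So (C1) gives (7.4), with the arguments in either order.

*Step 4: positivity.* For $g=g_0$ we have $g_1=m$. On the diagonal, the symmetric part of $\bar B'\bar Q$ is $\gtrsim\vartheta^{-1}I$, because $H''\asymp I$. Taking a square root and using (C3), the main term of (7.8) is at least
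$$\vartheta^{-1}\big(c\|\kappa Vu^t\|_m^2-C\vartheta^{-1}\|Vu^t\|_m^2\big).$$

Suppose $U=\kappa_1(s)U_0$ with $U_0$ constant along lines. Write $\kappa_1$ as a finite sum $\sum c_i(s)\kappa(s-\tau_i)$ with smooth $c_i$. Then $U=\sum c_i(s)\,(\kappa U)\circ\phi_{-\tau_i}$. By (3.1) and (C1),
$$\|U\|_{\mathfrak m}\lesssim\|\kappa U\|_{\mathfrak m}\qquad(\mathfrak m=m,\ m_+).\tag{7.9}$$
This applies to $U=Vu^t$. Since $\vartheta_0$ is large, (7.3) follows. ∎

**Lemma 8.** *For either family of cutoffs,*
$$\sup_tN(u)\lesssim\vartheta^{7/16}\Big(1+E(u)+\int_{-1}^1K(u)^2dt\Big)^{3/8}.$$

*Proof.* By (5.1) and Hölder's inequality, $N\lesssim1+\vartheta^{1/4}D^{3/4}$. Form $\mathcal F_t(u,u)$ with $g=g_*=|\xi|^2m_+$. Integrating by parts once gives
$$\mathcal F_t(u,u)=\langle\mathrm{Op}(\kappa^2Jm_+(\xi,\eta-s\xi))\nabla u^t,\nabla u^t\rangle+O(D).$$
The function $\nabla u^t$ has the form required for (7.9), up to a term of norm $O(1)$. So (C3) and (7.9) give $\mathcal F_t+C\asymp1+D^2$ for a large constant $C$.

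By (7.2), $|\partial_t\mathcal F_t|\lesssim1+K^2+D^2$. At $t=1$, Lemma 3 gives $D^2\lesssim1+b_\vartheta(u)$. Gronwall's inequality yields
$$\sup_tD^2\lesssim1+b_\vartheta(u)+\int K^2dt.$$
Now use (6.2). ∎

## 8. The a priori bound

Put $\mathcal K(u)=\sum_{j,\vartheta}\int_{-1}^1K(u)^2dt$. The number $\mathcal Z=1+E(u)+\mathcal K(u)$ is finite for each $\varepsilon$.

Apply (5.5) with $g=g_0$ and $w=u$. The $\varepsilon^3$ term of $\dot g_0$ contributes $O(1)$, because the total measure is $O(\varepsilon^{-3})$. By Lemma 5 and (6.3), the interior term is at least $E(u)-C\mathcal Z^{3/4}$. By Lemmas 6–8,
$$\mathcal F(u,u)\ge c\mathcal K(u)-C\mathcal Z^{3/4}-C\sum_\vartheta\big(\vartheta^{-1/16}\mathcal Z^{7/8}+\vartheta^{-5/16}\mathcal Z^{3/8}\big).$$
The dyadic sums converge, and all powers of $\mathcal Z$ are below one. Therefore
$$E(u)+\mathcal K(u)\lesssim1+\varepsilon^{-2}\|X_ou\|_o\big(\|g_0u^\sharp\|_o+\|g_0\mathbf 1_\Omega u\|_o\big).\tag{8.1}$$

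In the original variables, an admissible multiplier is bounded and tends pointwise to zero. Hence $\|g\mathbf 1_\Omega f\|_o\to0$. Also $\|u^\sharp-\mathbf 1_\Omega u\|_o\lesssim\sqrt\varepsilon$ for every tame $u$. We can thus choose $\alpha(\varepsilon)\to0$, with $\alpha\ge\varepsilon^{1/4}$, so slowly that
$$\|gf^\sharp\|_o+\|g\mathbf 1_\Omega f\|_o=o(\alpha)\qquad(g=g_0,\ g_\flat).\tag{8.2}$$
**From now on $w$ is the function of Lemma 2 for this $\alpha$.** Then (8.1) gives
$$E(f)\lesssim1,\qquad E(w)+\mathcal K(w)\lesssim M^2.\tag{8.3}$$

## 9. The first integral has finite energy

We turn $w$ into a smooth specular function. For an outgoing collision $(y,v)$ on $\partial_j$, put
$$d=\mathsf Sw^\sharp(\mathcal R_y(y,v))-\mathsf Sw^\sharp(y,v),\qquad\delta(y)=\tfrac14\Big(1+\sum_{i\ne j}(\varepsilon h_i(y))^{-2}\Big)^{-1/2}.$$
Let $\kappa_2$ be a cutoff supported in $[-1,1]$ and equal to $1$ near $0$. Define the correction
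$$w_c(y+sv,v)=\kappa_2(s/\delta(y))\,d,$$
summed over the faces. Each summand is supported away from the other walls. Thus $\mathsf Sw^\sharp+w_c$ is specular. So is
$$w'=P(\mathsf Sw^\sharp+w_c),\qquad P=1-\varphi(|\eta|/2).$$

**Lemma 9.** *The function $w'$ is smooth, and Schwartz in $v$. For $\Theta\in L^2$,*
$$|\langle P\nabla w_c,\Theta\rangle|+|\langle PXw_c,\Theta\rangle|\lesssim\sum_{j,\ \vartheta\ge cM}\vartheta^{-1}(1+b_\vartheta(w))^{1/2}\|\Theta\|_{\bar\omega_\vartheta}+o(1)\|\Theta\|.$$

*Proof.* The jump $d$ vanishes unless $R_j(y,v)\ge M$. In that case, (4.3) lets us replace $w^\sharp$ by $w_j$. For $z=(y+sv,v)$ with $|s|\le1$, we then have $d=\mathsf Sw_j(\mathcal R_yz)-\mathsf Sw_j(z)$.

For a spatial displacement $|\ell|\le1$, let $y'$ be the collision point of the incoming line through $\mathcal R_y(z+\ell)$. Define $\theta(z,\ell)$ by
$$\mathcal R_{y'}\mathcal R_y(z+\ell)=z+\ell+\theta .$$
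Since $w$ is specular and $\mathsf s$ is radial,
$$d=\int\mathsf s(\ell)\big[w_j(z+\ell+\theta)-w_j(z+\ell)\big]\,d\ell .$$

Use the coordinates of §7, centred at $y$. The difference between reflection at a nearby point and reflection at the origin is a function of $(Y,\varepsilon x,\varepsilon v)$ with bounded derivatives. Hence the derivatives of $\theta$ of order $l\ge1$ are $O(\vartheta^{-l})$. Also $\theta(z,0)=0$. Therefore $\theta=\theta_1(z)\ell+O(\vartheta^{-2})$, with $\theta_1=O(\vartheta^{-1})$.

Write the bracket as $\int_0^1\theta\cdot\nabla_zw_j(z+\ell+r\theta)\,dr$. The field $\mathsf s(\ell)\ell$ is the gradient of a compactly supported function, so we can integrate by parts in $\ell$. This expresses $d$ as a finite sum of terms
$$\int_0^1\!\!\int c(z,\ell,r)\,(\partial^\gamma U)(z+\ell+r\theta)\,d\ell\,dr .$$
In each term, either $U=\nabla w_j$ and $c=O(\vartheta^{-1})$, or $U=w_j$ and $c=O(\vartheta^{-2})$. The same bounds hold for the derivatives of $c$.

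Multiply by the cutoffs and apply $P$, which is convolution in $v$ with a Schwartz function. For fixed $x$, the map $(\ell,v)\mapsto z+\ell+r\theta$ is $O(1/\vartheta)$-close to a translation, with all derivatives. Changing variables on unit balls therefore gives an operator on $U$ with a smooth kernel. All derivatives of this kernel decrease rapidly off the diagonal.

Where $\delta(y)\gtrsim1$, (C1) now bounds the pairings by
$$\big(\vartheta^{-1}\|\nabla w_j\|_{\bar\omega_\vartheta,m_+}+\vartheta^{-2}\|w_j\|_{\bar\omega_\vartheta}\big)\|\Theta\|_{\bar\omega_\vartheta}.$$
Lemma 3 gives the stated summand.

Split the remaining region dyadically according to the size $\delta$ of $\delta(y)$. On the support of $d$ we have $\delta\gtrsim1/\vartheta$, so the cutoffs have bounded derivatives. Applying $X$ costs a factor $1/\delta$. By (4.1), the unit neighbourhood of the support has measure $O(\varepsilon\vartheta^2\delta^2)$. Each piece therefore has $L^2$ norm
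$$\lesssim\vartheta^{-1}\delta^{-1}(\varepsilon\vartheta^2\delta^2)^{1/2}=\sqrt\varepsilon .$$
There are $O(\log^2\varepsilon)$ pieces. ∎

Write $\nabla w^\sharp=\chi\nabla w+(1-\chi)\nabla w^\sharp$. Then Lemma 3 gives
$$\|P\mathsf S\nabla w^\sharp\|_\Omega^2\lesssim E(w)+\sum b_\vartheta(w)/\vartheta.$$
Over $\Omega$ we have $X\mathsf Sw^\sharp=\mathsf S(\mathbf 1_\Omega Xw)$, and $\|Xw\|=\varepsilon^{-1/2}\|X_ow\|_o\to0$. Together with (6.2), (8.3) and Lemma 9, this yields
$$\|\nabla w'\|_\Omega+\|\mathbf 1_{|\eta|\le2}Xw'\|_\Omega\le C_M.\tag{9.1}$$

In original units the second norm is $O_M(\sqrt\varepsilon)$. Also $w'\to f$ in the original $L^2$ norms, both on $\Omega\times\mathbb R^n$ and on $\partial\Omega\times\mathbb R^n$. For the latter, note that away from grazing and corner collisions, $\mathsf S$ acts on boundary values as an approximate identity.

For $1\le\tau\le1/\varepsilon$, let $F_\tau=\tau F(\cdot/\tau)$. Let $\mathcal B^\varepsilon_\tau$ be the nonnegative form obtained from $\mathcal B_{F_\tau}$ by inserting the multiplier $1-\varphi(\varepsilon|\eta|_o)$ in both terms. Apply Lemma 1 to the radial function with derivative $F_\tau'\cdot(1-\varphi(\varepsilon|\eta|_o))$. For smooth specular $u$ this gives
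$$\mathcal B_\tau^\varepsilon(u,w')=\langle\varphi'(|\eta|)\,e\otimes e\,\nabla u,\nabla w'\rangle_\Omega-\langle Xu,\tilde Aw'\rangle_\Omega-\langle Xw',\tilde Au\rangle_\Omega.\tag{9.2}$$
The right side is in rescaled units. The operator $\tilde A$ is $\nabla$ composed with a multiplier in $\eta$ that has norm at most one and is supported in $|\eta|\le2$.

Taking $u=w'$ and using (9.1), we get
$$\mathcal B_\tau^\varepsilon(w',w')\le C_M,\qquad\text{uniformly in }\tau.\tag{9.3}$$
Take $M=M_0$ and let $\varepsilon\to0$ at fixed $\tau$. Lower semicontinuity gives
$$\sup_{\tau\ge1}\mathcal B_{F_\tau}(f,f)<\infty.\tag{9.4}$$
Choosing $\tau=4/\varepsilon$ in (9.4) shows that, in rescaled units,
$$\|\mathbf 1_{|\eta|\le2}\nabla f\|_\Omega\lesssim1.\tag{9.5}$$

We can now pass to the limit in Lemma 1 along these approximations of $f$, keeping the other function fixed. Hence (9.2) also holds for $u=f$, with $Xf=0$. The same limit justifies integrating $\nabla f$ by parts, with the boundary values of $f$, against smooth functions of bounded $v$-frequency.

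## 10. The energy vanishes

Take $\tau=1$. By (9.5), the functions
$$\Theta_1=\mathbf 1_\Omega\,\varphi'(|\eta|)\,e\otimes e\,\nabla f,\qquad\Theta_2=\mathbf 1_\Omega\tilde Af$$
are bounded in $L^2$. They do not depend on $M$. Pass to a sequence $\varepsilon\to0$ along which, for every $\vartheta$,
$$\sum_j\big(E_\vartheta(f)+\|\Theta_1\|^2_{\bar\omega_\vartheta}+\|\Theta_2\|^2_{\bar\omega_\vartheta}\big)+\vartheta^{-1}\longrightarrow\gamma_\vartheta .$$
By (8.3) and Fatou's lemma, $\sum\gamma_\vartheta<\infty$.

Call a quantity *small* if $\lim_{M\to\infty}\limsup_{\varepsilon\to0}$ of its absolute value is zero. Negligible terms in $(f,w)$ are small.

**Step 1: the layer errors are small.** For fixed $M$, the bound (6.3) allows dominated convergence in $\vartheta$. Using $\delta=1$ in (6.2), together with (8.3), we find
$$\limsup_{\varepsilon\to0}\mathcal L(f,w)\lesssim\sum_{\vartheta\ge cM}(M/\vartheta)^{1/2}\gamma_\vartheta^{1/2}.$$
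This tends to zero as $M\to\infty$.

Similarly, for $\Theta=\Theta_1,\Theta_2$, the summands in Lemma 9 are $O_M(\vartheta^{-3/4})$. Their upper limits are $O((M/\vartheta)\gamma_\vartheta^{1/2})$. Hence $\langle\Theta_1,P\nabla w_c\rangle$ and $\langle Xw',\Theta_2\rangle$ are small. By (9.2),
$$\mathcal B_1^\varepsilon(f,w')=\langle\nabla f,p_1\nabla w^\sharp\rangle_\Omega+\text{small}.$$

Integration by parts and Lemma 4 allow us to insert $\chi^2$ in the last integral. The result differs from $\mathcal E_{p_1}(f,w)$ by a term of the form (6.4), with amplitude $\chi(x)(\chi(x)-\chi(x'))p_1$. Therefore
$$\mathcal B_1^\varepsilon(f,w')=\mathcal E_{p_1}(f,w)+\text{small}.\tag{10.1}$$

**Step 2: $\sum_{j,\vartheta}K^\circ(f)^2\to0$, uniformly in $t$.** Since $\rho\gtrsim\langle\zeta\rangle$, the norm $\|\cdot\|_m$ is bounded by the $H^{-1/2}(\mathbb R^{2n})$ norm.

The maps $\upsilon\mapsto\Phi_t(y,\upsilon,s)$ have bounded derivatives. The measure $dz$ equals $\vartheta\,dy\,d\upsilon\,ds$ times a slow density comparable to one. So pullback, localized to the box, is bounded from $H^{1/2}$ to $L^2_{y,s}H^{1/2}_\upsilon$ with this measure. This follows by interpolation between $L^2$ and $H^1$. We apply the dual estimate.

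In the variable $\upsilon$, the fields $V$ are combinations of the fields $\varepsilon\mathcal W_l$, with $l$ ranging over the directions of $L'$. The coefficients are bounded and slow. Indeed, conjugation by $O_t$ introduces rotations within $L'$ with relative coefficient $O(\varepsilon\vartheta^{1/8})$, and
$$\upsilon_l\partial_{l'}-\upsilon_{l'}\partial_l=(\upsilon_l\mathcal W_{l'}-\upsilon_{l'}\mathcal W_l)/\upsilon_n .$$

Sum over the boundedly overlapping cutoffs and return to original units. We get
$$\sum_{j,\vartheta}K^\circ(f)^2\lesssim\sum_j\int_{\partial_j\times\mathbb R^n}\nabla^2h_j\Big(\mathcal Wf,\frac{\varepsilon}{\langle\varepsilon\eta\rangle}\mathcal Wf\Big).$$
The multiplier $\varepsilon/\langle\varepsilon\eta\rangle$ is at most $1/\langle\eta\rangle$ and tends pointwise to zero. The claim follows from (9.4) by dominated convergence.

**Step 3: for $g=g_\flat$, both $\mathcal F(f,w)$ and $\mathcal F(w,f)$ are small.** We have $\tilde K(f)\lesssim K^\circ(f)+\vartheta^{-1/2}\lesssim1$. So Lemma 8 and (8.3) give
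$$\tilde N(f)\lesssim\vartheta^{7/16},\qquad N(w)\le C_M\vartheta^{7/16}.$$
Moreover, $w^t=0$ in the zones $\vartheta<M/2$. By (7.4) and the Cauchy–Schwarz inequality, for either order of the arguments,
$$\sum_{j,\vartheta}|\mathcal F_1-\mathcal F_{-1}|\le C_M\sup_t\Big(\sum_{j,\vartheta} K^\circ(f)^2\Big)^{1/2}+C\sum_{\vartheta\ge M/2}\vartheta^{-5/16}.$$
This is small by Step 2. Now apply Lemma 6 and Step 1.

**Step 4: $\mathcal E_{p_1}(f,w)$ is small.** Average the identities (5.5) for $(f,w)$ and $(w,f)$, with $g=g_\flat$. By Lemma 2 and (8.2), the terms containing $Xw$ are
$$\lesssim\varepsilon^{-2}\cdot(M^2\varepsilon^2/\alpha)\cdot o(\alpha)=o(1).$$
The term $\varepsilon^3r_\flat$ of (5.4) also contributes $o(1)$. Indeed, $\varepsilon^3dz$ is the original measure, and $r_\flat$ tends strongly to zero in the original variables. So Lemma 5 and Steps 1 and 3 show that
$$\mathcal E_{p_1}(f,w)+\mathcal E_{c_\flat\Pi}(f,w)\quad\text{is small.}$$

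By (5.3) and $m\le1/|\eta|$,
$$|\mathcal E_{c_\flat\Pi}(f,w)|\lesssim E(w)^{1/2}\,\big\|\mathbf 1_{|\eta|\ge1}|\eta|^{-1/2}\Pi\nabla f\big\|_\Omega .$$
The square of the last norm is exactly the part of the interior term of $\mathcal B_F(f,f)$ with $|\eta|_o\ge1/\varepsilon$. By (9.4), it tends to zero. Hence $\mathcal E_{p_1}(f,w)$ is small.

**Step 5: conclusion.** By (10.1) and Step 4, $\mathcal B_1^\varepsilon(f,w')$ is small.

Write $\mathcal B_F(u,u)=\|\mathcal Tu\|^2$, where $\mathcal T$ has an interior component and a boundary component. Put $\mathcal T_\varepsilon=(1-\varphi(\varepsilon|\eta|_o))^{1/2}\mathcal T$. By (9.4), $\mathcal T_\varepsilon f\to\mathcal Tf$ strongly. For fixed $M$, the functions $\mathcal T_\varepsilon w'$ are bounded in $L^2$ by (9.3). They converge weakly to $\mathcal Tf$, because $w'\to f$ in the interior and on the boundary.

Thus $\mathcal B_1^\varepsilon(f,w')\to\mathcal B_F(f,f)$ for every $M\ge M_0$. The limit is small and does not depend on $M$, so it is zero. This proves (3.2), and with it Theorems 2 and 1. ∎
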